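\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,bbm}
\usepackage[colorlinks=false,pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\cf{\mathbbm{1}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\renewcommand\a{\mathfrak{a}}
\newcommand\eps{\varepsilon}
\newcommand\Om{\Omega}
\newcommand\om{\omega}
\newcommand\la{\lambda}
\newcommand\ga{\gamma}
\newcommand\si{\sigma}
\newcommand\Si{\Sigma}
\newcommand\del{\delta}
\newcommand\vt{\vartheta}
\newcommand\vel{\mathbf{v}}
\newcommand\ed{\mathrm{d}}
\newcommand\hA{\widehat A}
\newcommand\cO{\mathcal{O}}
\newcommand\dom{\mathcal{D}}
\newcommand\leqC{\lesssim}
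\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The second term in Weyl's law on Lipschitz domains]{The second term
in Weyl's law for elliptic systems on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two-term asymptotics for the eigenvalue counting functions of the
Neumann Laplacian, the Maxwell operator and the Lam\'e system on bounded
Lipschitz domains whose periodic billiard trajectories have measure zero.
For Riesz means of positive order no dynamical condition is needed, and the
result covers elliptic systems of any order with constant coefficients.
The main tool is a law of reflection for semiclassical measures at a
Lipschitz boundary.
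\end{abstract}

\maketitle

\section{Introduction}

For an elliptic boundary value problem on a bounded domain $\Om\subset\R^d$,
the number $N(\la)$ of eigenvalues not exceeding $\la$ is, to leading order,
proportional to the volume of $\Om$. In 1913 H.\ Weyl (\cite{We})
conjectured that there is a second term, proportional to the area of
$\partial\Om$. V.\ Ivrii proved this for the Laplacian on smooth domains in
which the periodic billiard trajectories have measure zero, cf.\ Theorem
\ref{Ivrii} below.

Both the second term and the dynamical condition make sense on a Lipschitz
domain. In this generality the published results concern averages of $N$,
namely the heat trace (\cite{Br}) and Riesz means (\cite{FL1,FL2}) of the
Laplacian. In this paper we prove Ivrii's theorem itself on Lipschitz
domains, for a class of systems with Dirichlet, natural or mixed boundary
conditions (cf.\ Theorem \ref{Count}). Our main concern is with problems
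whose eigenvalues are not monotone in the domain: the Neumann Laplacian,
the Maxwell operator, and the Lam\'e system with free boundary.

The Maxwell operator describes the cavity radiation that Weyl was studying.
The magnetic field $u$ of an eigenmode of a perfectly conducting cavity
$\Om\subset\R^3$ satisfies
\[
\rot\rot u=\la u,\quad\div u=0\quad\text{in }\Om,\qquad
\nu\cdot u=0,\quad\nu\times\rot u=0\quad\text{on }\partial\Om .
\]
For smooth cavities the surface terms of the two polarizations cancel
(\cite{BD,Sa}). For Lipschitz cavities the leading term is due to M.Sh.\
Birman and M.Z.\ Solomyak (\cite{BS}). We show that the cancellation persists
on Lipschitz domains (cf.\ Theorem \ref{Maxwell}). For an elastic body the
surface term gives the correction to Debye's law of specific heat computed
in \cite{DMO}; the smooth theory can be found in \cite{SV,CFLV}. We obtain
the same term for Lipschitz bodies (cf.\ Theorem \ref{Lame}).

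The proof has three parts. First, Davies' perturbation method gives local
trace bounds up to the boundary. They replace pointwise kernel bounds, which
fail for the Maxwell operator. A blow-up at almost every boundary point then
yields the surface term and the result on Riesz means (cf.\ Theorem
\ref{Riesz}). Second, we bound the contribution of all distances to the
boundary between the wavelength and the size of $\Om$ (cf.\ Proposition
\ref{Layer}). Third, we show that waves are reflected according to the
billiard law (cf.\ Proposition \ref{Reflect}).

The third part is the main difficulty. A Lipschitz boundary is flat to within
a wavelength only over a few wavelengths, so no parametrix is available. We
compute the energy flux at the scale of the wavelength instead. This requires
that most eigenfunctions in \emph{every} short spectral window have no more
energy density at the boundary than in the interior, up to a constant. We
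prove this by adding a potential near the boundary and estimating the
spectral shift (cf.\ Proposition \ref{Most}).

\smallskip
We write $\|\cdot\|$ for $L^2$-norms and operator norms, and $\|\cdot\|_1$,
$\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm. Further,
$\tau_hu=u(\cdot+h)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $D=-i\nabla$, and
$\om_d$ is the volume of the unit ball of $\R^d$. The relation $X\leqC Y$
means $X\le CY$ with $C$ independent of the large parameters, and $X\cong Y$
means $X\leqC Y\leqC X$. A quantity is \emph{negligible}, or
$O(\ell^{-\infty})$, if it is $O(\ell^{-k})$ for every $k$.

\section{Two-term asymptotics}

We first recall the classical result. Surface measure is denoted by $\si$.

\begin{theorem}\cite{Iv}\label{Ivrii}
Let $\Om\subset\R^d$ be a bounded smooth domain whose periodic billiard
trajectories have measure zero. Then, for the Dirichlet $(-)$ and the Neumann
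$(+)$ Laplacian,
\[
N(\la)=\frac{\om_d}{(2\pi)^d}|\Om|\la^{d/2}
\pm\frac{\om_{d-1}}{4(2\pi)^{d-1}}\si(\partial\Om)\la^{(d-1)/2}
+o(\la^{(d-1)/2}).
\]
\end{theorem}

The dynamical condition goes back to J.J.\ Duistermaat and V.\ Guillemin
(\cite{DG}). Yu.\ Safarov and D.\ Vassiliev (\cite{SV}) treat operators of
higher order and branching billiards on smooth domains. In \cite{BI,Iv2} the
regularity of the boundary is lowered to $C^1$ with a Dini-type condition.
For the Dirichlet and Neumann Laplacians on Lipschitz domains, R.M.\ Brown
(\cite{Br}) found the second term of the heat trace, and R.L.\ Frank and S.\
Larson (\cite[Theorem 1.1]{FL2}) that of all Riesz means of positive order.

From now on $\Om\subset\R^d$, $d\ge2$, is a bounded Lipschitz domain, i.e.\
it is locally the epigraph of a Lipschitz function. Let $L$ be the
self-adjoint operator in $L^2(\Om,\C^n)$ associated with a form $\a$ of one
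of the following two types.

\smallskip\noindent\textbf{(S)} For constant matrices
$a_{\alpha\beta}=a_{\beta\alpha}^*$,
\[
\a(u,v)=\sum_{|\alpha|=|\beta|=m}\int a_{\alpha\beta}\,\partial^\beta u\cdot
\overline{\partial^\alpha v}\,dx .
\]
The form domain $V$ is the closure in $H^m(\Om,\C^n)$ of the restrictions of
functions in $C_c^\infty(\R^d\setminus\Gamma)$. Here the Dirichlet part
$\Gamma\subset\partial\Om$ is closed, possibly empty, and its relative
boundary is a $\si$-null set. We assume $\a(u,u)\ge0$ and
$\|u\|_{H^m}^2\leqC\a(u,u)+\|u\|^2$ on $V$. The symbol
$a(\xi)=\sum a_{\alpha\beta}\xi^{\alpha+\beta}$ is then positive definite for
$\xi\ne0$.

\smallskip\noindent\textbf{(H)} On differential forms of a fixed degree,
$\a(u,v)=(\ed u,\ed v)+(\ed^*u,\ed^*v)$ and $V=\dom(\ed)\cap\dom(\ed^*)$,
where $\ed$ is the exterior derivative with its maximal domain. Here $m=1$
and $a(\xi)=|\xi|^2$. Smooth forms are dense in $\dom(\ed)$, so $\dom(\ed^*)$
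consists of the forms whose extension by zero has its codifferential in
$L^2(\R^d)$.

\smallskip
A point $y\in\partial\Om$ is \emph{regular} if $\partial\Om$ has a tangent
plane at $y$ and, in case (S), $y$ is not in the relative boundary of
$\Gamma$. Almost every point is regular. Let $\nu(y)$ be the inner unit
normal. Let $L_y$ be the operator given by the same form on the half-space
$\{x\cdot\nu(y)>0\}$; in case (S) its form domain is $H^m_0$ if $y\in\Gamma$
and $H^m$ otherwise. Put $s_0=d/(2m)$, $s_1=(d-1)/(2m)$ and
\[
C_0=\int\tr\cf_{[0,1]}(a(\xi))\,\frac{d\xi}{(2\pi)^d},\qquad
c_1(y)=(1+s_1)\int_0^\infty r_y(s)\,ds,\qquad C_1=\int_{\partial\Om}c_1\,d\si .
\]
Here $r_y(s)$ is the trace of the kernel of $(1-L_y)_+-(1-a(D))_+$ on the
diagonal, at distance $s$ from the boundary. We show in Section 3 that these
integrals converge. Finally, let $\la_j$ be the eigenvalues of $L$ and
$B(\ga,s)=\ga\int_0^1(1-t)^{\ga-1}t^s\,dt$.

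\begin{theorem}\label{Riesz}
For every $\ga>0$, as $\la\to\infty$,
\[
\sum_j(\la-\la_j)_+^\ga=B(\ga,s_0)\,C_0|\Om|\,\la^{\ga+s_0}
+B(\ga,s_1)\,C_1\la^{\ga+s_1}+o(\la^{\ga+s_1}).
\]
\end{theorem}

\begin{definition}
We call $L$ \emph{isotropic} if the distinct eigenvalues of $a(\xi)$ are
constant multiples $a_i(\xi)$ of $|\xi|^{2m}$. Their eigenprojections
$\pi_i(\xi)$ are then smooth for $\xi\ne0$. Let $\Si$ be the union of the
spheres $\{a_i=1\}$, with surface measure $d\xi$, and let
$\vel(\xi)=\nabla a_i(\xi)=2m\xi/|\xi|^2$ on $\Si$.

A \emph{trajectory} is a path $(x(t),\xi(t))$ which moves in $\Om\times\Si$
with constant $\xi$ and velocity $\vel(\xi)$, except for finitely many
reflections. A reflection takes place at a regular point $y$. It replaces
$\xi$, where $\xi\cdot\nu(y)<0$, by any $\eta\in\Si$ with the same tangential
component and $\eta\cdot\nu(y)>0$. A point of $\Om\times\Si$ is
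\emph{periodic} if some trajectory of positive duration starts and ends there.
\end{definition}

\begin{theorem}\label{Count}
Let $L$ be isotropic, and assume that the periodic points form a null set in
$\Om\times\Si$. Then, as $\la\to\infty$,
\[
N(\la)=C_0|\Om|\,\la^{s_0}+C_1\la^{s_1}+o(\la^{s_1}).
\]
\end{theorem}

\begin{remark}
(1) If $a(\xi)=|\xi|^{2m}$, the trajectories are those of the ordinary
billiard. Thus Theorem \ref{Ivrii} holds on Lipschitz domains; the constants
are computed in Section 6. Theorem \ref{Count} also covers mixed boundary
conditions, and clamped or free plates.

(2) We do not remove the dynamical condition. For the ordinary billiard it
holds, for instance, in polytopes and in convex analytic domains (cf.\
\cite{SV}). For planar domains see also the recent preprint \cite{Pl}.

(3) For branching billiards, \cite{SV} assumes in addition a non-blocking
condition. In our setting it holds automatically, as we show in the first
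step of the proof of Theorem \ref{Count}.

(4) The error in Theorem \ref{Riesz} admits no rate on Lipschitz domains,
already for the Dirichlet Laplacian (\cite{FL3}).
\end{remark}

\section{Off-diagonal estimates and Riesz means}

We rescale the wavelength to $1$. Let $R=\la^{1/(2m)}$ be large, $U=R\Om$,
and $\del(x)=\dist(x,\R^d\setminus U)$. Let $A$ be the operator of the form
$\a$ on $U$, so that $A$ is unitarily equivalent to $L/\la$, and let
$A_0=a(D)$ on $\R^d$. Functions on $U$ and operators in $L^2(U)$ are extended
by zero. We put $\|u\|_V^2=\a(u,u)+\|u\|^2$. In case (S) this is equivalent to
the $H^m(U)$-norm uniformly in $R$, by coercivity and the interpolation
inequalities. We often use $|\{0<\del\le\ell\}|\leqC\ell R^{d-1}$.

We shall also need the operators $H=A+Y$ with a real potential $|Y|\le1/2$.
The first lemma is Davies' perturbation method (\cite{Da}). For the form (H)
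on vector fields the method is carried out in \cite[Section 3]{KU}.

\begin{lemma}\label{Davies}
There is $c>0$ such that, for $|z|\le3$, $\eta=\dist(z,[-\frac12,\infty))>0$,
$|\varrho|\le c\eta$ and $y\in\R^d$,
\[
\bigl\|e^{\varrho\langle x-y\rangle}(H-z)^{-1}
e^{-\varrho\langle x-y\rangle}\bigr\|_{L^2\to V}\leqC\eta^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\phi=\langle x-y\rangle$. The product rule gives
$|\a(e^{-\varrho\phi}u,e^{\varrho\phi}v)-\a(u,v)|
\leqC|\varrho|\,\|u\|_V\|v\|_V$. The spectral theorem gives
$\|(H-z)^{-1}\|_{V'\to V}\leqC\eta^{-1}$. Hence the twisted operator is
inverted by a Neumann series.
\end{proof}

\begin{lemma}\label{Trace}
\textbf{a)} For $u\in V$ and $|h|\le1$ we have
$\|\tau_hu-u\|^2_{L^2(\R^d)}\leqC|h|\,\|u\|_V^2$.

\textbf{b)} Let $p=4d+1$, $b=c/4$ and $E_y=e^{-b\langle x-y\rangle}$. Then
$\|E_y^2(1+H)^{-p}E_y^{-1}\|_1\leqC1$ for all $y$.
\end{lemma}

\begin{proof}
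a) We translate along a cone of directions, as in \cite{Sav}. By a partition
of unity we may assume that $U$ is an epigraph. Then $U+h\subset U$ for $h$ in
an open cone. Every $h$ is a difference of two vectors of the cone of length
$O(|h|)$, so let $h$ lie in the cone. We have
\[
\|\tau_hu-u\|^2_{L^2(\R^d)}=2\Re(u-\tau_hu,u)_{L^2(U)} .
\]
In case (S) this is at most $2|h|\,\|\nabla u\|\,\|u\|$. In case (H),
Cartan's formula gives $\tau_hu-u=\ed Ku+K\ed u$ on $U$, where
$K=\int_0^1\tau_{th}\iota_h\,dt$ has norm at most $|h|$. Since
$(\ed Ku,u)=(Ku,\ed^*u)$, the claim follows.

b) Let $E=E_y^{1/p}$. Replace $u\in V$ by its averages over cubes of side
$\eps$ inside $B(y,1/\eps)$, and by zero outside. This map has rank
$O(\eps^{-2d})$, and by a) it changes $Eu$ by $O(\eps^{1/2}\|u\|_V)$. So
$E\colon V\to L^2$ has singular values $O(j^{-1/(4d)})$ and is bounded in the
Schatten class $S_p$. The operator in b) is the product of the $p$ operators
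$E\cdot E^{j}(1+H)^{-1}E^{-j}$, $j=2p-1,\dots,p$. Now use Lemma \ref{Davies}
and H\"older's inequality.
\end{proof}

Both lemmas also hold for $A_0$ and for the half-space operators $L_y$; one
approximates $\phi$ by bounded functions. The form of $L_y$ is non-negative
and coercive, as one sees by inserting a fixed test function on $U-Ry$ and
letting $R\to\infty$.

In what follows $f$ is a bounded Borel function vanishing on $[2,\infty)$.
By Lemma \ref{Trace}, $\|\cf_Bf(H)\|_1\leqC r^d\|f\|_\infty$ for every ball
$B$ of radius $r\ge1$. Thus there is a density $e_H(\cdot,f)$, with bounded
integrals over unit balls, such that $\tr\chi f(H)\chi=\int\chi^2e_H(x,f)\,dx$.
For $A_0$ it is a constant $e_0(f)$. Moreover, $\cf_Bf(H)\cf_B$ is a product of
two trace class operators, so it lies in $S_{1/2}$. If $X$ is the difference
of two such operators, multiplied on both sides by contractions, then
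$\|X\|_1\le\|X\|^{1/2}\sum_js_j(X)^{1/2}$ gives
\begin{equation}\label{interp}
\|X\|_1\leqC r^d\,\|f\|_\infty^{1/2}\,\|X\|^{1/2}.
\end{equation}

From now on $|Y|\le\frac12e^{-b\del}$. An operator $P$ is \emph{localized at
scale} $\ell\ge1$ if $\|P\|\le1$ and $P=\cf_SP$ for a set
$S\subset\{\del\ge\ell\}$ of diameter $O(\ell)$.

\begin{lemma}\label{Interior}
If $P$ is localized at scale $\ell$ and $f\in C_c^\infty(-2,2)$, then for
every $k$
\[
\|(f(H)-f(A_0))P\|\leqC\ell^{-k}\|f\|_{C^{k+3}} .
\]
\end{lemma}

\begin{proof}
We may assume $P=\cf_{B(y,\ell/4)}$ with $\del(y)\ge\ell$. Take a cut-off
$\zeta$ supported in $B(y,3\ell/4)$ and equal to $1$ on $B(y,\ell/2)$. For
$u=(A_0-z)^{-1}Pv$ we have $\zeta u\in\dom(H)$ and
\[
(H-z)^{-1}Pv-u=(\zeta-1)u-(H-z)^{-1}\bigl([A_0,\zeta]u+Y\zeta u\bigr).
\]
By Lemma \ref{Davies} and interior elliptic regularity, the norm of the
right-hand side is $\leqC|\Im z|^{-2}e^{-c'|\Im z|\ell}\|v\|$. Insert this in
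the Helffer--Sj\"ostrand formula (\cite[Chapter 8]{DS}), with an extension
$\tilde f$ supported in $|z|\le3$ and satisfying
$|\bar\partial\tilde f|\leqC\|f\|_{C^{k+3}}|\Im z|^{k+2}$.
\end{proof}

Let $f_\ga(t)=(1-t)_+^\ga$ for $t\ge-1$, with $f_0=\cf_{[-1,1]}$, and put
$r_\ga=e_H(\cdot,f_\ga)-e_0(f_\ga)$. We claim that for $\ga\ge0$ and $\eps>0$
\begin{equation}\label{crude}
\int_{U\cap B(y,1)}|r_\ga|\,dx\leqC(1+\del(y))^{-(1+\ga)(1-\eps)} .
\end{equation}
Let $\ell=\del(y)-1$ be large and $T=\ell^{1-\eps}$. There are
$f_\pm\in C_c^\infty(-2,2)$ with $f_-\le f_\ga\le f_+$ on $[-1,\infty)$,
$\|f_\pm\|_{C^k}\leqC T^k$ and $e_0(f_+-f_-)\leqC T^{-1-\ga}$. By Lemma
\ref{Interior} and \eqref{interp}, the integral of
$e_H(\cdot,f_\pm)-e_0(f_\pm)$ over any subset of $B(y,1)$ is negligible. Since
$e_H$ is monotone in $f$, this proves \eqref{crude}.

\begin{lemma}\label{Blowup}
Let the origin be a regular point of $\partial\Om$, and let $A_\Pi$ be the
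operator on the corresponding half-space $\Pi$. As $R\to\infty$,
$(1+A)^{-1}\to(1+A_\Pi)^{-1}$ strongly. Moreover,
$e_A(\cdot,f)\to e_{A_\Pi}(\cdot,f)$ in $L^1_{\rm loc}(\R^d)$ if $f$ is
continuous or $f=f_0$.
\end{lemma}

\begin{proof}
Every compact subset of $\Pi$ eventually lies in $U$, and every compact set
disjoint from $\overline\Pi$ is eventually disjoint from $U$. For compactly
supported $v$, the functions $(1+A)^{-1}v$ form a relatively compact set in
$L^2$, by Lemmas \ref{Davies} and \ref{Trace} a). So it suffices to identify
weak limits $u$.

In case (S), $u\in H^m(\Pi)$. If $0\in\Gamma$, then also $u\in H^m(\R^d)$, so
$u\in H_0^m(\Pi)$, and we pass to the limit in the weak equation with test
functions in $C_c^\infty(\Pi)$. If $0\notin\Gamma$, we use test functions in
$C_c^\infty(\R^d)$. In both cases $u=(1+A_\Pi)^{-1}v$.

In case (H), the operator $\mathfrak D=\ed+\ed^*$ on forms of all degrees is
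self-adjoint, and $A$ is a part of $\mathfrak D^2$. Let $u$ be a weak limit of
$(\mathfrak D\pm i)^{-1}v$. Then $\ed u\in L^2(\Pi)$, the codifferential of $u$
lies in $L^2(\R^d)$, and the equation holds in $\Pi$ in the sense of
distributions. Hence $u=(\mathfrak D_\Pi\pm i)^{-1}v$. Take the difference of
the two resolvents.

Now let $f\ge0$ be continuous and $B$ a ball. The operators
$\cf_B\sqrt f(A)$ and their adjoints converge strongly. By Lemma \ref{Trace}
a) the former map the unit ball into a fixed compact set, so they converge in
norm. They are bounded in trace norm, hence they converge in Hilbert--Schmidt
norm. This gives convergence of the densities in $L^1(B)$. Finally, $1$ is not
an eigenvalue of $A_\Pi$, since otherwise every positive number would be one,
by dilation. So $f_0$ can be squeezed between continuous functions.
\end{proof}

Fix a smooth decreasing function $\Theta$ with $\Theta=1$ on $[0,1]$ and
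$\Theta=0$ on $[2,\infty)$. For $K\ge1$ and $f$ as in Lemma \ref{Blowup},
\begin{equation}\label{surface}
R^{1-d}\int_U\Theta(\del/K)\,e_A(x,f)\,dx\longrightarrow
\int_{\partial\Om}\int_0^\infty\Theta(s/K)\,e_{L_y}(s\nu(y),f)\,ds\,d\si(y).
\end{equation}
To see this, use a partition of unity and work in a chart where
$\Om=\{x_d>\varphi(x')\}$. By Fubini's theorem, the left-hand side is the
integral over $y'$ of the integral of $\Theta e_A$ over the column above the
unit cube centred at $Ry'$. The column integrals are bounded. By Lemma
\ref{Blowup} they converge for almost every $y'$ to
$(1+|\nabla\varphi(y')|^2)^{1/2}$ times the inner integral in
\eqref{surface}. So dominated convergence applies. The same argument applies
with the constant $e_0(f)$ in place of the densities.

\begin{proof}[Proof of Theorem \ref{Riesz}]
Take $H=A$. By \eqref{crude},
$R^{1-d}\int_{\del>K}|r_\ga|\leqC K^{-\ga/2}$. By Lemma \ref{Blowup}, the bound
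\eqref{crude} holds uniformly for the operators $L_y$ as well. Hence
\eqref{surface} shows that $R^{1-d}\int_Ur_\ga$ has a limit $C(\ga)$, and that
$C(1)=C_1/(1+s_1)=B(1,s_1)C_1$. This is the asserted expansion with second
coefficient $C(\ga)$. Riesz means of higher order are Riemann--Liouville
integrals of those of lower order. Therefore $C(\ga)/B(\ga,s_1)$ does not
depend on $\ga$.
\end{proof}

\section{The remainder near the boundary}

In this section and the next, $L$ is isotropic. For $\ga=0$ the bound
\eqref{crude} is not integrable. We improve it by following each wave in the
direction of time in which it stays inside longer, an idea of R.\ Seeley
(\cite{Se}).

Fix $\psi\in C_c^\infty(\frac34,\frac54)$ with $0\le\psi\le1$ and $\psi=1$ near
$1$. We take its support so small that $\psi(a(\xi))=\pi_i(\xi)$ near each
sphere $\{a_i=1\}$. Put
\[
\kappa_T(t)=\psi(t)\bigl(1+T^2(t-1)^2\bigr)^{-1},\qquad
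G^T(t)=\psi(t)\,G(T(t-1))
\]
for a function $G$. Fix a Schwartz function $g\ge0$ with $\int g=1$ and Fourier
support in $[-1,1]$, which is positive on $[-3,3]$. For large $C$ the functions
\[
G_\pm=g*\bigl(\cf_{(-\infty,0]}\pm C(1+t^2)^{-1}\bigr)
\]
satisfy $G_-^T\le\psi f_0\le G_+^T$ and $G_+^T-G_-^T\cong\kappa_T$. Their
Fourier transforms are smooth away from $0$. We abbreviate
$\Delta_P(f)=\tr P^*(f(H)-f(A_0))P$.

\begin{lemma}\label{Tauber}
Let $P$ be localized at scale $\ell$, let $1\le T\le\ell^2$, and suppose that
\begin{equation}\label{agree}
\bigl\|P^*\bigl(e^{-itH}\psi(H)-e^{-itA_0}\psi(A_0)\bigr)P\bigr\|
=O(\ell^{-\infty})
\end{equation}
for $0\le t\le T$, or for $-T\le t\le0$.

\textbf{a)} If $G'\in L^1$ and $G$ has Fourier support in $[-1,1]$, then
$\Delta_P(G^T)=O(\ell^{-\infty})$.

\textbf{b)} We have $|\Delta_P(f_0)|+\tr P^*\kappa_T(H)P
\leqC\tr P^*\kappa_T(A_0)P+O(\ell^{-\infty})$.
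\end{lemma}

\begin{proof}
Taking adjoints, we get \eqref{agree} for $|t|\le T$. In
\[
G(s)=G(0)+\frac1{2\pi}\int_{-1}^1\widehat{G'}(t)\,\frac{e^{its}-1}{it}\,dt
\]
substitute $s=T(H-1)$ and $s=T(A_0-1)$. After multiplication by $\psi$,
compression by $P$ and subtraction, the integrand has norm
$\leqC\min\{T,\ell^{-k}/|t|\}$. With \eqref{interp} this proves a). By Lemma
\ref{Interior}, $\Delta_P((1-\psi)f_0)$ is negligible. Now b) follows from a)
applied to $G_\pm$.
\end{proof}

We use operators $P=\chi q(D)$ with $0\le\chi,q\le1$. Here $\chi$ is a fixed
test function, translated, and dilated by a factor between $\ell^{1/2}$ and
$O(\ell)$. Then
\[
\tr P^*\kappa_T(A_0)P=(2\pi)^{-2d}\iint\tr\kappa_T(a(\xi))\,
|\widehat\chi(\xi-\eta)|^2q(\eta)^2\,d\eta\,d\xi .
\]
Let $\ell^{-1/4}\leqC\vt\le1$. The region $|\xi-\eta|>\vt/2$ is negligible, so
up to negligible terms
\begin{equation}\label{free}
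\tr P^*\kappa_T(A_0)P\leqC\|\chi\|^2_{L^2}\cdot
\begin{cases}
\vt^{d-1}T^{-1}&\text{if $q$ is supported in a ball of radius $\vt$,}\\
\vt^{-1}T^{-2}&\text{if $q=0$ within distance $\vt$ of $\Si$.}
\end{cases}
\end{equation}

For $x\in U$ and a unit vector $\om$, let $I(x,\om)$ be the length of the
\emph{chord} through $x$, i.e.\ of the component of $U\cap(x+\R\om)$ containing
$x$. Put $J_U(x)=\int_{S^{d-1}}I(x,\om)^{-1}d\om$. Then
$J_U(x)=R^{-1}J_\Om(x/R)$. Moreover $J_\Om\in L^1(\Om)$. Indeed, for fixed
$\om$ the integral of $1/I$ over $\Om$ is the integral over $\om^\perp$ of the
number of chords, which is at most $\si(\partial\Om)$ by the area formula.

Let $W=e^{-2b\del}$ and
$r^\mu=e_H(\cdot,\cf_{[-1,\mu]})-C_0\mu^{s_0}$.

\begin{prop}\label{Layer}
Let $H=A+sW$, $|s|\le\frac14$, and $\mu\in[\frac12,2]$. Let $K$ be large and
$M\ge1$. If a Lipschitz function $\phi$ vanishes for $\del\le K$ and satisfies
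$|\phi|\le1$ and $|\nabla\phi|\le M/\del$, then
\[
\Bigl|\int_U\phi\,r^\mu\,dx\Bigr|\leqC\int_U|\phi|\,J_U\,dx+MK^{-1/16}R^{d-1}.
\]
\end{prop}

\begin{proof}
After a dilation we have $\mu=1$ and a potential with $|Y|\le\frac12e^{-b\del}$.

\textbf{Step 1:} Write $\phi=\sum\phi_\ell$ over dyadic $\ell\ge K/16$, where
$\phi_\ell$ is supported in $\{4\ell\le\del\le16\ell\}$,
$|\nabla\phi_\ell|\leqC M/\ell$ and $\sum|\phi_\ell|=|\phi|$. Let $\chi_y$ be a
bump function of radius $\ell^{1/2}$ centred at $y$. Then $\phi_\ell$ differs
from $\|\chi_0\|^{-2}\int\phi_\ell(y)\chi_y^2\,dy$ by $O(M\ell^{-1/2})$, and
only where $\del\cong\ell$. By \eqref{crude} with $\eps=1/8$, the difference
contributes $O(M\ell^{-3/8}R^{d-1})$. It remains to estimate
$\int\chi_y^2r^1\,dx$ for $4\ell\le\del(y)\le16\ell$.

\textbf{Step 2:} Put $\Lambda_*=\max\{\ell,\min\{\ell^{9/8},c'R\}\}$ with a small
$c'>0$. Let $\Lambda(y,\om)$ be the largest $\Lambda\le\Lambda_*$ such that one
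of the two segments $y\pm[0,\Lambda]\om$ lies in $\{\del\ge\ell^{15/16}\}$. Then
$\Lambda(y,\om)\ge\ell$. We claim that
\begin{equation}\label{local}
\Bigl|\int\chi_y^2\,r^1\,dx\Bigr|\leqC\|\chi_y\|^2
\Bigl(\int_{S^{d-1}}\frac{d\om}{\Lambda(y,\om)}+\ell^{-3/2}\Bigr).
\end{equation}
Let $\vt=\ell^{-1/4}$. Choose a partition $q_0^2+\sum_{j\ge1}q_j^2=1$ with
$O(\vt^{1-d})$ members. For $j\ge1$, $q_j$ is supported in a ball
$B(\xi_j,\vt)$ with $\xi_j\in\Si$, and $q_0$ vanishes within distance $\vt/4$ of
$\Si$. With $P_j=\chi_yq_j(D)$, the integral in \eqref{local} is
$\sum_j\Delta_{P_j}(f_0)$. For $P_0$, Lemma \ref{Interior} gives \eqref{agree}
with $T=\ell^{7/8}$. By Lemma \ref{Tauber} and \eqref{free}, its contribution is
$O(\|\chi_y\|^2\ell^{-3/2})$.

Let $j\ge1$, and let $\tilde q$ be a bump function at scale $\vt$, equal to $1$
on $B(\xi_j,2\vt)$. Up to a negligible operator, $e^{-itA_0}\psi(A_0)P_j$ equals
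\[
u(t)=\bigl(e^{-ita_i}\pi_i\tilde q\bigr)(D)P_j
\]
for the appropriate $i$. Let $|t|\leqC\ell^{9/8}$, so that
$|t|\vt\leqC\ell^{7/8}$. Integration by parts in $\xi$ shows that $u(t)$ and its
derivatives are negligible outside the ball of radius $\ell^{15/16}/4$ about
$y+t\vel(\xi_j)$; each integration gains at least a factor $\ell^{-1/2}$. Put
$\om_j=\xi_j/|\xi_j|$, and take the segment that defines $\Lambda(y,\om_j)$. Let
$\zeta$ be a cut-off which is $1$ within distance $\ell^{15/16}/4$ of it and $0$
beyond twice that distance. As long as $y+t\vel(\xi_j)$ lies on the segment,
$\zeta u(t)$ takes values in $\dom(H)$ and $(i\partial_t-H)\zeta u$ is
negligible. By Lemma \ref{Interior}, $\zeta u(0)-\psi(H)P_j$ is negligible too.
Duhamel's formula gives \eqref{agree} with $T\cong\Lambda(y,\om_j)$. Hence
$|\Delta_{P_j}(f_0)|\leqC\|\chi_y\|^2\vt^{d-1}/\Lambda(y,\om_j)$. Sum over $j$
and average over all rotations of the partition to obtain \eqref{local}.

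\textbf{Step 3:} Fix $\om$ and write $\Lambda=\Lambda(y,\om)$, $I=I(y,\om)$. If
$\Lambda=\Lambda_*$, then $1/\Lambda\leqC\ell^{-9/8}+1/I$, because $I\leqC R$.
Otherwise $\Lambda<c'R$. Let $\Lambda'$ be the dyadic number in
$(\Lambda,2\Lambda]$. Both segments $y\pm[0,\Lambda']\om$ meet
$\{\del<\ell^{15/16}\}$. If both leave $U$, then $I\le4\Lambda$. The remaining
$y$ belong to the set $X(\Lambda')$ of points of the layer for which one of
these segments lies in $U$ and meets $\{\del<\ell^{15/16}\}$.

For small $c'$, such a segment lies in one of finitely many charts in which
$U=\{x_d>\varphi(x')\}$. The minimum of $x_d-\varphi(x')$ on the segment is then
positive and $O(\ell^{15/16})$. As a function of $y_d$, this minimum has
derivative $1$. Thus $|X(\Lambda')|\leqC\ell^{15/16}R^{d-1}$. Summing over
$\Lambda'\ge\ell$, we get
\[
\int\frac{|\phi_\ell(y)|}{\Lambda(y,\om)}\,dy\leqC
\int\frac{|\phi_\ell(y)|}{I(y,\om)}\,dy+\ell^{-1/16}R^{d-1}.
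\]
Integrate over $\om$, use \eqref{local}, and sum over $\ell$.
\end{proof}

We record three estimates for later use. Put $\hA=R(A-1)$, $\hA_0=R(A_0-1)$ and
$Q_M=\cf_{[-M,M]}(\hA)$. The choice $\phi=1-\Theta(\del/K)$ shows that
$\int_Ur^\mu=O(R^{d-1})$. Therefore
\begin{equation}\label{cluster}
\tr\cf_{[\mu,\mu+1/R]}(A)\leqC R^{d-1}\qquad(\tfrac34\le\mu\le\tfrac54).
\end{equation}
Next, for fixed $M$,
\begin{equation}\label{nomass}
\lim_{\eps\to0}\limsup_{R\to\infty}R^{1-d}\|\cf_{\{\del\le\eps R\}}Q_M\|_2^2=0 .
\end{equation}
Indeed, the part with weight $\Theta(\del/K)$ tends to $0$ by \eqref{surface},
since $1$ is not an eigenvalue of $L_y$. To the weight
$\Theta(\del/(\eps R))-\Theta(\del/K)$ we apply Proposition \ref{Layer} at
$\mu=1\pm2M/R$. This bounds its part by a multiple of
$M\eps+K^{-1/16}+\int_{\dist(x,\partial\Om)\le2\eps}J_\Om$.

Finally, let $\chi\in C_c^\infty(\Om)$ and $\chi_R=\chi(\cdot/R)$. The velocities
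are bounded on the support of $\psi(a)$. So the Duhamel argument of Step 2 gives
$t_0=t_0(\chi)>0$ with
\begin{equation}\label{short}
\bigl\|\bigl(e^{-itH}\psi(H)-e^{-itA_0}\psi(A_0)\bigr)\chi_R\bigr\|
=O(R^{-\infty})\qquad(|t|\le t_0R).
\end{equation}

\section{The law of reflection}

A unit vector spread evenly over $U$ has mass $O(1/R)$ within a wavelength of
the boundary. We show that this holds on most of the range of $Q_M$. We use the
following case of Krein's formula (cf.\ \cite[Chapter 8]{Ya}). Here $N(H,\mu)$
is the number of eigenvalues of $H$ not exceeding $\mu$.

\begin{fact}\label{Krein}
Let $X$ have finite rank, $s\in\R$ and $\Im z>0$. If $m_j$ are the eigenvalues
of $X^*(A-z)^{-1}X$, then, with principal values of the argument,
\[
\int\bigl(N(A,\mu)-N(A+sXX^*,\mu)\bigr)\Im\frac1{\mu-z}\,d\mu
=\sum_j\arg(1+sm_j).
\]
\end{fact}

\begin{prop}\label{Most}
Let $M\ge1$ and $\eps>0$. There is $C$ such that for all large $R$ there is an
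orthogonal projection $Q\le Q_M$ with
\[
\operatorname{rank}(Q_M-Q)\le\eps R^{d-1},\qquad\|e^{-b\del}Q\|^2\le C/R .
\]
\end{prop}

\begin{proof}
\textbf{Step 1:} Put $\Xi(\mu)=N(A-sW,\mu)-N(A+sW,\mu)\ge0$. We claim that there
are $s>0$ and $M'\ge M$ such that, for large $R$ and $T=R/M'$,
\begin{equation}\label{shift}
T\int_{|\mu-1|\le3/T}\Xi(\mu)\,d\mu\leqC\eps R^{d-1},
\end{equation}
with a constant independent of $\eps$.

Choose $\chi\in C_c^\infty(\Om)$ with $0\le\chi\le1$ and
$\int(1-\chi^2)J_\Om\le\eps$. We write $\Xi(\mu)$ as the integral of a difference
of two densities and split it according to
\begin{equation}\label{split}
1=\Theta(\del/K)+\phi+\chi_R^2\qquad\text{on }U.
\end{equation}
If $K$ is large, the part with $\phi$ is $O(\eps R^{d-1})$ by Proposition
\ref{Layer}. By \eqref{surface} there are $\mu_0>0$ and smooth $f_\pm$ such that
$f_-\le\cf_{[-1,\mu]}\le f_+$ on $[-1,\infty)$ for $|\mu-1|\le\mu_0$, and
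$\int\Theta(\del/K)e_A(x,f_+-f_-)\,dx\le\eps R^{d-1}$ for large $R$. We have
$\|f_\pm(A\mp sW)-f_\pm(A)\|=O(s)$. By \eqref{interp}, the part with $\Theta$ is
therefore at most $2\eps R^{d-1}$ for these $\mu$, if $s$ is small.

Now let $M'=\max\{M,1/t_0(\chi)\}$ and integrate against $Tg(T(\mu-1))\,d\mu$ over
$|\mu-1|\le\mu_0$. Up to a negligible error, this turns $\cf_{[-1,\mu]}$ into
$(1-\psi)f_0+G^T$ with $G(t)=\int_t^\infty g$. So the part with $\chi_R^2$ becomes
negligible, by Lemma \ref{Interior}, \eqref{short} and Lemma \ref{Tauber} a).
Since $\Xi\ge0$ and $g>0$ on $[-3,3]$, we obtain \eqref{shift}.

\textbf{Step 2:} Let $z=1+i/T$. Let $Z$ be the spectral projection for
$[1/s,\infty)$ of the compact operator $W^{1/2}\Im(A-z)^{-1}W^{1/2}$, and let $k$
be its rank. Put $X=W^{1/2}Z$, and define $\Xi'$ like $\Xi$ with $XX^*\le W$ in
place of $W$. Then $0\le\Xi'\le\min\{k,\Xi\}$. The $k$ eigenvalues $m_j$ of
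$X^*(A-z)^{-1}X$ on the range of $Z$ satisfy $\Im(sm_j)\ge1$. Seen from such a
point $sm_j$, the interval $[-1,1]$ subtends an angle of at most $\pi/2$. So Fact
\ref{Krein} gives
\[
\int\Xi'(\mu)\Im\frac1{\mu-z}\,d\mu
=\sum_j\bigl(\arg(1+sm_j)-\arg(1-sm_j)\bigr)\ge\frac{k\pi}2 .
\]
The region $|\mu-1|>3/T$ contributes at most $k(\pi-2\arctan3)<k$. Hence
\eqref{shift} yields $k\leqC\eps R^{d-1}$.

Since $\Im(A-z)^{-1}\ge\frac T2Q_M$, the operator $W^{1/2}Q_M$ has at most $k$
singular values whose square is $2/(sT)$ or more. We obtain $Q$ by removing the
corresponding singular vectors from the range of $Q_M$. It remains to rename
$\eps$.
\end{proof}

We turn to semiclassical measures. Their behaviour at boundaries of class
$C^{1,1}$ was studied by P.\ G\'erard and \'E.\ Leichtnam (\cite{GL}). We apply
them to sequences $u=u_R$ of Hilbert--Schmidt operators with values in
$L^2(\R^d,\C^n)$, that is, to functions with values in a Hilbert space. We put
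$(u,u')_*=R^{1-d}\tr(u'^*u)$ and $\|u\|_*^2=(u,u)_*$. The following is standard
(cf.\ \cite{GMMP}, and \cite{LP} for mixed states).

\begin{fact}\label{Wigner}
Let $\|u\|_*$ be bounded. Along a subsequence there is a non-negative
matrix-valued measure $\mathbf m$ with
$(\varphi(x/R,D)u,u)_*\to\tr\int\varphi\,d\mathbf m$ for all matrix symbols
$\varphi\in C_c^\infty(\R^{2d})$. Over an open set on which
$(A_0-1)u\to0$, the measure is carried by $\xi\in\Si$ and satisfies
$\mathbf m=\pi_i\mathbf m\pi_i$ on $\{a_i=1\}$. If $\mathbf m$ has these two
properties everywhere, the measure of $e^{-it\hA_0}u$ is the image of $\mathbf m$
under $(x,\xi)\mapsto(x+t\vel(\xi),\xi)$.
\end{fact}

Call $u$ \emph{narrow} if $uu^*\leqC\kappa_R(A)$. By \eqref{cluster}, $\|u\|_*$ is
then bounded and $\|(A-1)u\|_*\to0$. By \eqref{short}, Lemma \ref{Tauber} b) and
\eqref{free}, $\tr\mathbf m$ has a \emph{density} $\rho$ on $\Om\times\Si$. On
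compact sets it is bounded in terms of the constant in the definition. The same
estimates and \eqref{nomass} show that no mass escapes to the boundary or to
infinite frequency. Thus $\int\rho=\lim\|u\|_*^2$.

Let $u(t)=e^{-it\hA}G(\hA)\psi(A)P$, where $G$ is a Schwartz function and
$\|P\|\le1$. Then $u(t)$ and $\partial_tu(t)$ are narrow. By the Arzel\`a--Ascoli
theorem, the densities of $u(t)$ exist for all $t$ along one subsequence, and
they are continuous in $t$ with values in $L^1$.

\begin{prop}\label{Reflect}
Suppose that the density of $u(0)$ vanishes outside a compact set
$\cO\subset\Om\times\Si$. Let $\cO_t$ be the set of endpoints of the trajectories
of duration $t$ that start in $\cO$. Then, for $t>0$, the density of $u(t)$
vanishes almost everywhere outside $\cO_t$.
\end{prop}

\begin{proof}
All sets defined below in terms of trajectories are analytic, hence measurable.

\textbf{Step 1:} Take $Q$ from Proposition \ref{Most} and put $w(t)=Qu(t)$. Then
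\[
(i\partial_t-\hA)w=f,\qquad f(t)=[\hA,Q_M-Q]u(t).
\]
Thus $\|f\|_*\leqC M\sqrt\eps$. By \eqref{cluster},
$\|w-u\|_*\leqC\sqrt\eps+M^{-1}$. Choosing first $M$ and then $\eps$, we can make
both as small as we like. Both $w$ and $f$ are narrow. Let $\rho(t,x,\xi)$ and
$\rho_f(t,x,\xi)$ be their densities along a further subsequence, extended by zero
for $x\notin\Om$. It suffices to prove
\begin{equation}\label{leak}
\int_{\cO_t^c}\rho(t)\le\int_{\cO^c}\rho(0)+2\int_0^t\!\!\int\sqrt{\rho\rho_f}.
\end{equation}
In the rest of the proof, constants may depend on $M$ and $\eps$.

Put $\tilde w=R^{1/2}w$. By Proposition \ref{Most}, $e^{-b\del}\tilde w$ is bounded
in operator norm, and $(A-1)\tilde w=O(R^{-1/2})$ has its range in that of $Q_M$.
Hence $\tilde w=(1+A)^{-p}(2^p\tilde w+O(R^{-1/2}))$, and likewise for $A\tilde w$.
For $\del(y)\le10$ we have $E_y\leqC e^{-b\del}$, so Lemma \ref{Trace} gives
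\begin{equation}\label{energy}
\|E_y\tilde w\|+\|E_y^2\tilde w\|_1+\|E_y^2A\tilde w\|_1\leqC1\qquad(\del(y)\le10).
\end{equation}
Let $\theta$ be a function with bounded derivatives, equal to $0$ for $\del\le2$ and
to $1$ for $\del\ge4$. The operator $\tilde g=[A_0,\theta]\tilde w$ is supported in
$\{2\le\del\le4\}$. By interior regularity, $\|\tilde g\|\leqC1$. In the same way
$\|\partial_t\tilde g\|\leqC1$. On $\R^d$ we have
\begin{equation}\label{source}
(i\partial_t-\hA_0)\theta w=\theta f-R^{1/2}\tilde g .
\end{equation}

\textbf{Step 2:} Let $\zeta\in C_c^\infty(\R\times\R^d)$, $\zeta_R=\zeta(t,x/R)$,
$|h|\le1$, and $\varphi=\zeta e^{ih\cdot\xi}$. We differentiate
$(\zeta_R\theta\tau_hw,w)_*$ in $t$ and integrate. The commutator which appears is
\[
iR[A_0,\zeta_R\theta]\tau_h=\bigl((\nabla\zeta)_R\cdot(\nabla a)(D)+O(1/R)\bigr)
\theta\tau_h+iR\,\zeta_R[A_0,\theta]\tau_h .
\]
By interior regularity and \eqref{nomass}, the derivatives of $w$ up to order $2m$
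have small mass on $\{1\le\del\le\eps'R\}$ for small $\eps'$. Also
$\pi_i(\nabla a)\pi_i=\vel\pi_i$ on $\Si$. So Fact \ref{Wigner} gives
\begin{equation}\label{weak}
\int(\partial_t\varphi+\vel\cdot\nabla_x\varphi)\rho+\int\varphi S
=-\lim R^{1-d}\iint\zeta_R\,j_h\,dx\,dt .
\end{equation}
Here $S$ comes from the joint measure of $f$ and $w$, so that
$|S|\le2\sqrt{\rho\rho_f}$. Further,
\[
j_h=i\sum_k[A_0,\theta]\tau_hu_k\cdot\overline{u_k},\qquad u_k=\tilde we_k,
\]
for any orthonormal basis $(e_k)$. By \eqref{energy} and interior regularity, $j_h$ is
bounded in $L^1$ on unit balls, and Lipschitz in $h$ in the same sense.

The functions $e^{ih\cdot\xi}$ span a dense subspace of $C(\Si)$. So \eqref{weak}
shows that $\partial_t\rho+\vel\cdot\nabla_x\rho=S$ for $x\in\Om$. Thus $\rho$ is
absolutely continuous along almost every chord in space-time. It has limits at both
ends, which we denote by $\rho(t,y,\xi)$, $y\in\partial\Om$. By the area formula,
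almost every line meets $\partial\Om$ in finitely many points, all of them regular,
and crosses transversally there.

\textbf{Step 3:} We claim that the flux entering $\Om$ is bounded:
\begin{equation}\label{inflow}
\rho(t,y,\xi)\,\vel(\xi)\cdot\nu(y)\leqC1\qquad\text{for a.e.\ $(t,y,\xi)$ with }
\xi\cdot\nu(y)>0 .
\end{equation}
Let $0<s\le1$, and apply Duhamel's formula to \eqref{source} on $[t-s,t]$. With
$X_s=\int_0^se^{-is'\hA_0}ds'$, the term containing $\tilde g$ is
\[
iR^{1/2}\Bigl(X_s\tilde g(t-s)+\int_0^sX_{s'}(\partial_t\tilde g)(t-s')\,ds'\Bigr).
\]
We test with $q(D)\chi_R$, where $\chi$ and $q$ are bump functions on $B(x_0,r)$ and
$B(\xi_0,c'r)$, with $\xi_0\in\Si$ and $r,c'$ small. Since $\tilde g$ and
$\partial_t\tilde g$ are bounded in norm, we have to estimate
$\|q(D)\chi_RX_{s'}\cf_{\{2\le\del\le4\}}\|_2^2$ for $s'\le s$.

Up to a negligible error we may insert, to the right of $\chi_R$, a frequency cut-off
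to $B(\xi_0,2c'r)$. Consider the column of the kernel at a point $x_1$ of the layer.
The branches $a_j$ with $a_j(\xi_0)\ne1$ contribute $O(1/R)$ to its $L^2$-norm. For the
remaining branch, integration by parts in $\xi$ shows that only those times
$s''\in[0,s]$ matter for which $x_1/R+s''\vel(\xi_0)\in B(x_0,2r)$. They form an
interval $\mathcal I(x_1)$. By Plancherel's theorem in the variable $a_i(\xi)$, the
squared norm of the column is $\leqC r^{d-1}|\mathcal I(x_1)|/R+O(R^{-2})$.

We integrate over $x_1$. In the limit, the squared $*$-norm of the tested term is at most
a constant times the measure of $B(x_0,4r)\times B(\xi_0,c'r)$ for the image of
$ds''\,d\si(y)\,d\xi$ under $(s'',y,\xi)\mapsto(y+s''\vel(\xi),\xi)$. The density of this
image is given by the area formula. The other two terms of Duhamel's formula are covered
by Fact \ref{Wigner}. Letting $r\to0$, we find that almost everywhere, and for all
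rational $s$,
\[
\rho(t,x,\xi)\leqC\rho(t-s,x-s\vel,\xi)+s\int_0^s\rho_f(t-s',x-s'\vel,\xi)\,ds'
+\sum_{y\in\partial\Om\cap[x-s\vel,x]}\frac1{|\vel\cdot\nu(y)|}.
\]
On a fixed line let $x$ tend to an entry point $y$, and let $s\to0$ in such a way that
$x-s\vel\notin\overline\Om$. This gives \eqref{inflow}.

Integrating along chords, we see that the flux leaving $\Om$ is also finite on bounded
time intervals. So we may integrate by parts along chords on the left of \eqref{weak}.
The result is
\begin{equation}\label{flux}
\lim R^{1-d}\iint\zeta_R\,j_h\,dx\,dt=\iint\zeta F_h\,d\si\,dt,\qquad
F_h(t,y)=\int_\Si e^{ih\cdot\xi}\rho\;\vel\cdot\nu\,d\xi .
\end{equation}

\textbf{Step 4:} We show that
\begin{equation}\label{tangent}
|F_h(t,y)|\leqC|h\cdot\nu(y)|\qquad\text{for a.e. }(t,y).
\end{equation}
Work in a chart with horizontal coordinates $x'$. Let $\beta\in C_c^\infty(\R^{d-1})$ be
real with $\int\beta=1$, let $\ell\ge1$, and put
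\[
\Phi_R(t,y')=\ell^{1-d}\int\beta\bigl((x'-Ry')/\ell\bigr)\,j_h(t,x)\,dx ,
\]
where we integrate over the dilated chart. These functions are bounded. By \eqref{flux},
for fixed $\ell$ they converge weakly to $F_h\,d\si/dy'$. So it suffices to show that
$\limsup|\Phi_R(t,y')|\leqC|h\cdot\nu(y)|+1/\ell$ at every regular point $y$. We take
$y=0$. Since $j_h$ is Lipschitz in $h$, we may assume that $h$ is tangential.

By \eqref{energy} we can choose the basis $(e_k)$ so that
$\|E_0^2u_k\|+\|E_0^2Au_k\|\leqC1/k$. Along a subsequence, each $E_0u_k$ converges
weakly, each $u_k$ converges in $H^{2m-1}_{\rm loc}(\Pi)$, and $\theta$ converges locally
with all derivatives. We keep the names for the limits. By dominated convergence in $k$,
\[
\lim\Phi_R(t,0)=i\ell^{1-d}\sum_k\bigl([A_0,\theta]\tau_hu_k,\beta_\ell u_k\bigr),
\qquad\beta_\ell=\beta(x'/\ell).
\]
Before the limit, $u_k=2(1+A)^{-1}u_k+O(R^{-1/2})$. For compactly supported $v$, the
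functions $E_0^{-1}(1+A)^{-1}v$ converge in $L^2$, by Lemmas \ref{Davies} and
\ref{Blowup}. So the limits satisfy $u_k=2(1+A_\Pi)^{-1}u_k$, where the resolvent acts in
the weighted space. In particular $\|E_z^2u_k\|_V\leqC\|E_z^2u_k\|$ for all $z$, and
\[
\a(u_k,v)=(u_k,v)\qquad\text{for all compactly supported $v$ in the form domain of }A_\Pi.
\]
Since $h$ is tangential, $u_k'=\tau_hu_k$ satisfies the same equation. The function
$(1-\theta)\beta_\ell$ has bounded support in $\overline\Pi$, and
\[
\bigl([A_0,\theta]u_k',\beta_\ell u_k\bigr)
=\a\bigl(u_k',(1-\theta)\beta_\ell u_k\bigr)-\a\bigl((1-\theta)u_k',\beta_\ell u_k\bigr).
\]
If we move $\beta_\ell$ to the first argument in the last term, both terms become
$((1-\theta)\beta_\ell u_k',u_k)$ and cancel. The error contains derivatives of
$\beta_\ell$. It is $\leqC\ell^{-1}\sum_z\|E_z^2u_k\|^2$, where $z$ runs through
$O(\ell^{d-1})$ points of $\partial\Pi$. By \eqref{energy} and Fatou's lemma,
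$\sum_k\|E_z^2u_k\|^2\leqC1$. Hence $\lim\Phi_R(t,0)=O(1/\ell)$, which proves
\eqref{tangent}.

\textbf{Step 5:} For almost every $(t,y)$, \eqref{tangent} holds for all rational $h$ with
$|h|\le1$, and $F_h(t,y)$ is an entire function of $h$. So it vanishes for all tangential
$h$. This means that the arriving and the departing flux have the same image under the
map $(t,y,\xi)\mapsto(t,y,\xi_{\tan})$.

The property $(x,\xi)\in\cO_t$ does not change along a chord in space-time. Call a triple
$(t,y,\xi_{\tan})$ \emph{reached} if a chord with this property arrives at it. A departing
chord has the property if and only if its triple is reached. So the flux into the chords
without the property is the flux departing from triples that are not reached. This equals
the flux arriving at these triples, all of which comes from chords without the property.
Integrating $\partial_t\rho+\vel\cdot\nabla_x\rho=S$ over the chords without the property,
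we obtain \eqref{leak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Count}]
\textbf{Step 1:} We claim that for almost every point of $\Om\times\Si$ and every $T$, the
trajectories of duration at most $T$ starting there form a finite tree. By time reversal,
the same then holds for trajectories ending there.

If the tree is infinite, K\"onig's lemma gives a branch with infinitely many reflections
in finite time. It converges to a boundary point. In a chart around that point, the last
component of $\nu$ is bounded below by a positive constant. Each reflection adds a positive
multiple of $\nu$ to $\xi$, and $\xi$ is bounded. So the jumps of $\xi$ are summable, and
$\xi$ eventually stays on one sphere. From then on the branch is an ordinary billiard
trajectory.

The chords of $\Om$, labelled by $\xi\in\Si$, carry the finite measure
$d\si(y)\,d\xi_{\tan}$. By the area formula it is the same at either end. Hence passing to
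the next chord on a prescribed sphere is injective and preserves this measure. By
Poincar\'e's recurrence theorem, almost no ordinary billiard trajectory has infinitely many
reflections in finite time. The preimage of this null set under the countably many finite
sequences of reflections is null.

\textbf{Step 2:} Let $\chi\in C_c^\infty(\Om)$, $0\le\chi\le1$, and
$F(s)=\int\check F(t)e^{-its}dt$ with $\check F\in C_c^\infty(\R\setminus\{0\})$. We show that
\begin{equation}\label{noreturn}
\tr\chi_RF(\hA)\psi(A)\chi_R=o(R^{d-1}).
\end{equation}
By conjugation we may assume that $\check F$ is supported in $[t_1,T]$ with $t_1>0$. We may
also pass to subsequences. Let $t_2<t_1/2$ be small, and let $G$ be a real Schwartz function
with $|G|\le1$ and Fourier support in $[-t_2,t_2]$. We can arrange that $G\to1$ locally
uniformly as $t_2\to0$. By \eqref{cluster}, it then suffices to prove \eqref{noreturn} with
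$FG^2$ and $\psi^2$ in place of $F$ and $\psi$.

Choose finite partitions $\chi^2=\sum\chi_k^2$ and $1=q_0^2+\sum q_l^2$. Here $q_0$ vanishes
near $\Si$, and all other members are smooth with supports of diameter at most $\vt$. By
Lemma \ref{Tauber} b) and \eqref{free}, the terms with $q_0$ are $o(R^{d-1})$. Enumerate the
other operators $(\chi_k)_R\,q_l(D)$ as $P_j$, and put
$u_j(t)=e^{-it\hA}G(\hA)\psi(A)P_j$. The remaining trace is
\[
R^{d-1}\int\check F(t)\sum_j(u_j(t),u_j(0))_*\,dt .
\]
Let $\rho_j(t)$ be the density of $u_j(t)$. By \eqref{short}, $\rho_j(0)$ vanishes outside the
compact set $\cO^j$ swept out from the support of $\chi_kq_l$ by the free motion during
$|t|\le t_2$. For small $t_2$ all these sets lie in a compact set
$\mathcal K\subset\Om\times\Si$ independent of the partitions. Since
$\sum_ju_j(t)u_j(t)^*\le G(\hA)^2\psi(A)^2$, the sum $\sum_j\rho_j(t)$ is bounded on
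$\mathcal K$, independently of $t$ and of the partitions. By the Cauchy--Schwarz inequality
and Proposition \ref{Reflect},
\[
\limsup\sum_j|(u_j(t),u_j(0))_*|
\le\sum_j\Bigl(\int_{\cO^j\cap\cO^j_t}\rho_j(t)\Bigr)^{1/2}\Bigl(\int\rho_j(0)\Bigr)^{1/2}
\leqC|Z_\vt|^{1/2}
\]
for $t\in[t_1,T]$. Here $Z_\vt$ is the set of those $(x,\xi)\in\mathcal K$ at which there ends
a trajectory of duration in $[t_1,T]$ that starts within distance $C\vt$ of the segment
$\{(x+s\vel(\xi),\xi):|s|\le2t_2\}$. The sets $Z_\vt$ decrease as $\vt\to0$. If a point of
their intersection has a finite tree, then one of these trajectories starts on the segment
itself. Since $2t_2<t_1$, the point is periodic. By Step 1 and the hypothesis,
$|Z_\vt|\to0$. This proves \eqref{noreturn}. The same statement for $A_0$ holds because
$\int F=0$.

\textbf{Step 3:} For $T\ge1$ split $G_\pm(Ts)$ into a function with integrable derivative and
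Fourier support in $[-t_0,t_0]$, and a function $F$ as in Step 2. By \eqref{short}, Lemma
\ref{Tauber} a) and Step 2, we have $\Delta_{\chi_R}(G_\pm^{TR})=o(R^{d-1})$ for $H=A$. As in
the proof of Lemma \ref{Tauber} b), it follows that
$\limsup R^{1-d}|\int\chi_R^2r^1|\leqC1/T$. Therefore $\int\chi_R^2r^1=o(R^{d-1})$.

Now split $R^{1-d}\int_Ur^1=\la^{-s_1}(N(\la)-C_0|\Om|\la^{s_0})$ according to \eqref{split}.
The first part converges by \eqref{surface}, and the third tends to zero. By Proposition
\ref{Layer}, the second is arbitrarily small if we choose first $\chi$ and then $K$. Hence the
whole expression converges. Integrating in $\la$ and comparing with Theorem \ref{Riesz} for
$\ga=1$, we find that the limit is $C_1$.
\end{proof}

\section{The Maxwell operator}

We first compute $c_1$ for the form (H) in degree $k$. Reflect a form in the half-space
across the boundary. The form belongs to the form domain exactly when the reflected form has
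$\ed u,\ed^*u\in L^2(\R^d)$, that is, when it lies in $H^1(\R^d)$. So $L_y$ is the direct sum
of $\binom{d-1}k$ Neumann and $\binom{d-1}{k-1}$ Dirichlet Laplacians. For these, the method of
images gives $r_y(s)=\pm(2\pi)^{-d}\int(1-|\xi|^2)_+e^{2is\xi_d}d\xi$. By Fourier inversion,
$c_1=\pm\frac14(2\pi)^{1-d}\om_{d-1}$, as in Theorem \ref{Ivrii}. Hence for $k$-forms
\[
c_1=\frac{\om_{d-1}}{4(2\pi)^{d-1}}\left(\binom{d-1}k-\binom{d-1}{k-1}\right).
\]

Now let $d=3$ and $k=1$, so that $\a(u,u)=\|\rot u\|^2+\|\div u\|^2$ with the boundary
condition $\nu\cdot u=0$. The Helmholtz projection commutes with $L$ (\cite[Section 3]{KU}).
The \emph{Maxwell operator} is the part of $L$ in the divergence-free fields with vanishing
normal component. Let $\la_j^M$ be its eigenvalues and $N_M$ their counting function. The
gradients of the non-constant Neumann eigenfunctions form an orthogonal basis of the
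complementary subspace, and they are eigenfunctions of $L$. So $N_M=N-N_{\rm Neu}+1$. Both $N$
and $N_{\rm Neu}$ have $c_1=1/(16\pi)$, and Theorems \ref{Riesz} and \ref{Count} give the
following result.

\begin{theorem}\label{Maxwell}
Let $\Om\subset\R^3$ be a bounded Lipschitz domain. For every $\ga>0$,
\[
\sum_j(\la-\la^M_j)_+^\ga=B(\ga,\tfrac32)\,\frac{|\Om|}{3\pi^2}\,\la^{\ga+3/2}+o(\la^{\ga+1}).
\]
If the periodic points of the ordinary billiard in $\Om$ have measure zero, then
\[
N_M(\la)=\frac{|\Om|}{3\pi^2}\,\la^{3/2}+o(\la).
\]
\end{theorem}

\section{The Lam\'e system}

Let $c_t,c_l>0$ be the speeds of transverse and longitudinal waves, with
$d\,c_l^2>2(d-1)c_t^2$. The elastic energy is
\[
\a(u,u)=\int_\Om\tfrac12c_t^2\,|\nabla u+(\nabla u)^T|^2+(c_l^2-2c_t^2)\,|\div u|^2\,dx .
\]
By Korn's inequality this form is of type (S). The body is clamped on $\Gamma$ and free on the
rest of the boundary. The eigenvalues of the symbol are $c_t^2|\xi|^2$ and $c_l^2|\xi|^2$. So
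$L$ is isotropic, and a trajectory may change its type of wave at a reflection. By rotation
invariance, $c_1(y)$ takes one value $c_{\rm cl}$ on $\Gamma$ and another value $c_{\rm fr}$
elsewhere, and neither depends on $\Om$.

\begin{theorem}\label{Lame}
Let $\Om\subset\R^d$ be a bounded Lipschitz domain, and let $\Gamma$ be as in {\rm(S)}. The
expansion of Theorem \ref{Riesz} holds for the Lam\'e system with
\[
C_0=\frac{\om_d}{(2\pi)^d}\Bigl(\frac{d-1}{c_t^d}+\frac1{c_l^d}\Bigr),\qquad
C_1=c_{\rm cl}\,\si(\Gamma)+c_{\rm fr}\,\si(\partial\Om\setminus\Gamma).
\]
If the periodic points of the branching billiard have measure zero, then
\[
N(\la)=C_0|\Om|\,\la^{d/2}+C_1\la^{(d-1)/2}+o(\la^{(d-1)/2}).
\]
\end{theorem}

Taking $\Om$ smooth shows that $c_{\rm cl}$ and $c_{\rm fr}$ are the coefficients of the smooth
theory. Explicit formulae for them are given in \cite{CFLV}.

\end{document}
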